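# Incompressible Euler limit from the Boltzmann equation with a diffusive wall for analytic data, in all Mach–Reynolds scalings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the incompressible Euler equations with heat transport from the hard-sphere Boltzmann equation in a 3D half space. The wall is diffusely reflecting, or of Maxwell type with a fixed accommodation coefficient. The Euler flow has general decaying analytic data, and the Mach number $\varepsilon$ and the inverse Reynolds number $\kappa$ tend to zero independently. Earlier results required either a shear flow or $\varepsilon$ exponentially small in terms of $\kappa$. For suitably prepared kinetic data the $L^2$ error is $O(\kappa^{1/4}+\varepsilon)$, and the power $\kappa^{1/4}$ is sharp.

## 1. Introduction

The passage from the Boltzmann equation to the equations of fluid motion is part of Hilbert's sixth problem. When the limiting fluid is inviscid, solid walls are a principal obstruction. This paper concerns the incompressible Euler limit near a wall that thermalizes the gas.

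Let the Strouhal and Mach numbers equal $\varepsilon$ and let the Knudsen number be $\delta:=\kappa\varepsilon$, so that the Reynolds number is $1/\kappa$. In $\Omega=\mathbb T^2\times\mathbb R_+\ni(x_h,x_3)$ the equation reads
$$\varepsilon\partial_tF+v\cdot\nabla_xF=\delta^{-1}Q(F,F),\tag{1.1}$$
where $Q$ is the symmetrized hard-sphere operator. We write $M_{\rho,u,\Theta}$ for the Maxwellian with density $\rho$, velocity $u$ and temperature $\Theta$, and $\mu=M_{1,0,1}$. Fix $\alpha\in(0,1]$. For $x_3=0$ and $v_3>0$ we impose
$$F(v)=(1-\alpha)F(v_h,-v_3)+\alpha\sqrt{2\pi}\,\mu(v)\int_{v_3'<0}F(v')|v_3'|\,dv'.\tag{1.2}$$
Diffuse reflection is the case $\alpha=1$. The expected limit is
$$\partial_tu_E+u_E\cdot\nabla u_E+\nabla p_E=0,\quad \nabla\cdot u_E=0,\quad \partial_t\theta_E+u_E\cdot\nabla\theta_E=0,\quad u_{E,3}|_{x_3=0}=0.\tag{1.3}$$

An Euler flow slips along the wall, so its local Maxwellian violates (1.2). A layer of thickness $\sqrt\kappa$ forms, and the energy method loses a factor $\exp(Ct/\sqrt\kappa)$. To our knowledge, this difficulty has been overcome in the following cases.

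- Jang and Kim [11] proved the limit for analytic data and $\alpha=1$ when $\varepsilon\le\exp(-C/\sqrt\kappa)$. Cao, Jang and Kim [5] added heat transport, again for exponentially small $\varepsilon$.
- Kim and Nguyen [13] reached $\varepsilon\sim\kappa^N$ with $N$ large, for shear flows with $O(\sqrt\kappa)$ perturbations.
- Jiang, Wang, Wu and Zhang [12] treated shear flows with $\alpha\in(0,1]$, general cutoff kernels and $\kappa=\varepsilon$. They discussed other powers formally.

We remove both the relation between $\varepsilon$ and $\kappa$ and the shear assumption.

**Theorem 1 (Informal statement).** *Let $(u_E,\theta_E)$ solve (1.3) with decaying analytic data. There is $T>0$ such that, for every small $\varepsilon$ and every $\kappa\in(0,1]$, the problem (1.1)–(1.2) has nonnegative solutions on $[0,T]$ with*
$$\sup_{0\le t\le T}\Big\|\frac{F-\mu}{\varepsilon\sqrt\mu}-\Big(u_E\cdot v+\theta_E\frac{|v|^2-5}{2}\Big)\sqrt\mu\Big\|_{L^2(\Omega\times\mathbb R^3)}\lesssim\kappa^{1/4}+\varepsilon .$$

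The precise statement is Theorem 4.

**Remark 1.** The theorem covers $\delta=\varepsilon^q$ for every $q>1$, and also $\kappa$ smaller than any prescribed function of $\varepsilon$. The Euler data need only be divergence free and tangent to the wall. No further compatibility condition is imposed on them.

**Remark 2.** As in the works above, the kinetic data are prepared. Ours form an exponentially small ball around a datum produced by the proof. This class differs from the one in [11], so that result is not literally a special case of ours. We do not prove the limit when $F|_{t=0}$ is exactly the local Maxwellian of the Euler data, and we do not identify the Prandtl profile.

Without a wall, or with a nearly specular one, the Euler limit is known from the relative entropy method [18, 3]; see [2] for rough two-dimensional flows. Analytic methods for the inviscid limit go back to Sammartino and Caflisch [19]; see [15], and [21] for compressible fluids. For the Boltzmann equation they go back to Nishida [17]. Boundary layers can be unstable to non-analytic perturbations [9]. The works [12, 13] use the conservation laws to trade the singular normal derivative for a tangential one. The next three subsections describe our different route.

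### 1.1. Expansion in a moving vertical coordinate

We write $F=M+\varepsilon\delta\sqrt\mu\,q$, where the local Maxwellian $M$ is itself unknown. We use a vertical coordinate whose level surfaces move with the velocity of $M$, in the spirit of the von Mises transformation. Normal convection then disappears, and every nonlinear term in the fluid equations is controlled by a constant-coefficient resolvent estimate.

The Knudsen layer is treated by the penalization method of Ukai–Yang–Yu [20] and Golse [8], using the indefinite form of [6]. Analyticity in the normal variable comes from complex dilation, as in [1].

### 1.2. Solutions analytic in time

We do not solve an initial value problem for $M$ and $q$. We look for sums of exponentials $e^{\tau t+i\xi\cdot x_h}$. A balayage argument, related to Leont'ev's exponential series [14], moves all frequencies to a set on which $|\tau|\gtrsim1+|\xi|$ and the acoustic operator is elliptic. Division by $\tau$ then recovers one tangential derivative, uniformly in $\varepsilon$ and $\kappa$.

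### 1.3. Control of the remainder

We discard frequencies above $\Lambda:=\kappa^{-1}\varepsilon^{-1/2}$. The resulting error $e^{-c\Lambda}$ is much smaller than $e^{-C/\kappa}$ times any power of $\varepsilon$. As in Caflisch's scheme [4], a crude stability estimate then suffices. We use Guo's $L^2$–$L^\infty$ method [10].

## 2. Main Results

Let $Lf=-2\mu^{-1/2}Q(\mu,\sqrt\mu f)=\nu f-Kf$ and $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$. The null space $\mathcal N$ of $L$ has the basis
$$\varphi_0=\sqrt\mu,\qquad\varphi_i=v_i\sqrt\mu\ \ (i=1,2,3),\qquad\varphi_4=\tfrac{|v|^2-5}{2}\sqrt\mu .$$
Let $\varphi_i^*\in\mathcal N$ be the dual basis, $\mathbf P$ the orthogonal projection on $\mathcal N$, and $\Phi(U)=\sum_{i=0}^4U_i\varphi_i$. Put $w=e^{|v|^2/8}$ and $|g|_w=\sup_vw|g|$, and call the corresponding space $L^\infty_w$. Put $\|f\|_\infty=\sup_x|f|_w$ and $\|f\|_2=\|f\|_{L^2_{x,v}}$.

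We use the following classical facts (see [10] and [11, §3.1]). One has $\nu\sim1+|v|$, $\mathbf P\Gamma=0$, and
$$\langle Lg,g\rangle\gtrsim\|\nu^{\frac12}(\mathbf I-\mathbf P)g\|_{L^2_v}^2,\quad|\nu^{-1}\Gamma(f,g)|_w\lesssim|f|_w|g|_w,\quad\|\nu^{-\frac12}\Gamma(f,g)\|_{L^2_v}\lesssim|f|_w\|\nu^{\frac12}g\|_{L^2_v}.\tag{2.1}$$
The kernel $\mathbf k$ of $K$ satisfies
$$|\mathbf k(v,v')|\frac{w(v)}{w(v')}\lesssim\frac{e^{-c|v-v'|^2}}{|v-v'|},\qquad\int|\mathbf k(v,v')|\frac{w(v)}{w(v')}\,dv'\lesssim\frac1{1+|v|}.\tag{2.2}$$
The upper bounds also hold for the gain and loss parts separately.

Let $A_{ij}=(\mathbf I-\mathbf P)v_i\varphi_j$ and $B_i=v_i\varphi_4$ for $1\le i,j\le3$. Then $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$ are $O(e^{-|v|^2/5})$. For some $\eta_0,\eta_1>0$,
$$\langle\hat A_{ij},A_{lm}\rangle=\eta_0(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}-\tfrac23\delta_{ij}\delta_{lm}),\qquad\langle\hat B_i,B_j\rangle=\eta_1\delta_{ij}.$$

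Fix $\lambda_0\in(0,\frac12]$. Let $\mathcal H_\lambda=\{z:|\operatorname{Im}z|<\lambda\min(\operatorname{Re}z,1)\}$. For $g$ whose horizontal Fourier coefficients $g_\xi$ are holomorphic in $\mathcal H_\lambda$, set
$$\|g\|_{(\lambda)}=\sum_{\xi\in\mathbb Z^2}e^{\lambda|\xi|}\sup_{z\in\mathcal H_\lambda}e^{\lambda_0\operatorname{Re}z}|g_\xi(z)| .$$
Our assumption on the real data $(u_{in},\theta_{in})$ of (1.3) is
$$\nabla\cdot u_{in}=0,\qquad u_{in,3}|_{x_3=0}=0,\qquad\|(u_{in},\theta_{in},\nabla u_{in},\nabla\theta_{in})\|_{(\lambda_0)}<\infty.\tag{2.3}$$
The corresponding analytic solution is constructed in Appendix A. Set $f_E=\Phi(0,u_E,\theta_E)$ and
$$\varpi(y)=(1+y/\sqrt\kappa)^{-3/4}+\varepsilon(1+y)^{-3/4}.$$
In this section $T,\varepsilon_0,c,C,C_0$ depend only on $\alpha$, $\lambda_0$ and the norm in (2.3). Throughout, $0<\varepsilon\le\varepsilon_0$ and $0<\kappa\le1$.

### 2.1. Approximate solutions

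**Theorem 2.** *Assume (2.3). There is a real function $F^a=\mu+\varepsilon\sqrt\mu f^a$, defined for $|t|\le T$, that satisfies (1.2) and*
$$\varepsilon\partial_tF^a+v\cdot\nabla_xF^a-\delta^{-1}Q(F^a,F^a)=\varepsilon\sqrt\mu\,E,$$
*with*
$$|\nu^{-1}E|_w\le Ce^{-c\Lambda}\varpi(x_3),\qquad|f^a-f_E|_w\le C\varpi(x_3).$$
*Moreover $|\langle f^a,\varphi_j^*\rangle|\le C(\varepsilon+x_3/\sqrt\kappa)$ for $j=1,2,4$.*

### 2.2. Uniform control of the remainder

**Theorem 3.** *The negative part $h=F^a_-(0)/\sqrt\mu$ satisfies $\|h\|_2+\|h\|_\infty\le Ce^{-c\Lambda}$. Suppose that*
$$F_{in}=F^a(0)+\varepsilon\sqrt\mu\,r_{in}\ge0,\qquad\|r_{in}\|_2+\|r_{in}\|_\infty\le2\varepsilon^3e^{-C_0/\kappa}.$$
*Then (1.1)–(1.2) has a mild solution $F=F^a+\varepsilon\sqrt\mu\,r\ge0$ on $[0,T]$ with datum $F_{in}$, and $\|r(t)\|_2+\|r(t)\|_\infty\le\varepsilon$. It is unique among solutions with $\sup_t\|r\|_\infty\le1$.*

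### 2.3. Main Theorem

**Theorem 4.** *Assume (2.3). For all $0<\varepsilon\le\varepsilon_0$ and $0<\kappa\le1$ there is $F^*_{in}\ge0$ with the following property. Let*
$$F_{in}=F_{in}^*+\varepsilon\sqrt\mu\,g\ge0,\qquad\|g\|_2+\|g\|_\infty\le\varepsilon^3e^{-C_0/\kappa}.$$
*Then (1.1)–(1.2) has a solution $F=\mu+\varepsilon\sqrt\mu f\ge0$ on $[0,T]$ with datum $F_{in}$, unique in the sense of Theorem 3. For $0\le t\le T$,*
$$\|f(t)-f_E(t)\|_2\le C(\kappa^{1/4}+\varepsilon),\qquad|f-f_E|_w\le C\big(\varepsilon+(1+x_3/\sqrt\kappa)^{-3/4}\big).$$

*Proof.* Take $F_{in}^*=\max(F^a(0),0)$. For small $\varepsilon$ we have $C\varepsilon^{-1}e^{-c\Lambda}\le\varepsilon^3e^{-C_0/\kappa}$, uniformly in $\kappa\le1$. Hence Theorem 3 applies. The bounds follow from Theorem 2 and $\|\varpi\|_{L^2}\lesssim\kappa^{1/4}+\varepsilon$. ∎

**Corollary 5 (Euler limit and sharpness).** *These solutions satisfy $f\to f_E$ in $L^\infty(0,T;L^2)$ whenever $(\varepsilon,\kappa)\to(0,0)$. Suppose $(u_{E,h},\theta_E)(t)$ does not vanish identically on the wall. Then $\|f(t)-f_E(t)\|_2\ge c_t\kappa^{1/4}$ for all small $\varepsilon$, with $c_t>0$ independent of $\varepsilon$ and $\kappa$.*

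*Proof.* Only the lower bound needs proof. There are an open set $O\subset\mathbb T^2$ and $c_2>0$ such that $|(u_{E,h},\theta_E)|\ge2c_2$ on $O\times(0,c_1\sqrt\kappa)$ for all small $c_1$. By Theorems 2 and 3, the corresponding moments of $f$ are at most $C(\varepsilon+c_1)\le c_2$ there. ∎

## 3. Expansion around a local Maxwellian and source terms

The problem is invariant under
$$(t,\varepsilon,\kappa,u_E,\theta_E,p_E)\mapsto(t/T_0,\ \varepsilon/T_0,\ T_0\kappa,\ T_0u_E,\ T_0\theta_E,\ T_0^2p_E).$$
In proving Theorem 2 we may therefore take $T=\frac14$ and assume that the norm in (2.3) is at most a small number $\gamma$. In Sections 3 and 4, implicit constants depend only on $\lambda_0$ and $\alpha$.

### 3.1. Analytic function spaces

Let $\zeta=1-e^{-y}$ and $Z=\zeta\partial_y$. The flow of $Z$ is
$$\psi_a(y)=\log\big(1+e^a(e^y-1)\big),\qquad1/\psi_a'(y)=1+(e^{-a}-1)e^{-y}.$$
Fix a small $b_0>0$ and let $\mathcal P=\{\psi_{ib}(y):y>0,\ |b|<b_0\}\subset\mathcal H_{\lambda_0/8}$. A *profile* is a holomorphic function on $\mathcal P$ with values in $\mathbb C^n$ or $L^\infty_w$. For a frequency $k=(\tau,\xi)\in\mathbb C\times\mathbb Z^2$ put
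$$\varsigma=|\xi|+\varepsilon|\tau|,\qquad\mathfrak m=1+|\tau|+|\xi|+\kappa|\xi|^2,$$
$$|g|_X=\sup_{y>0,\,|b|<b_0}\frac{|g(\psi_{ib}(y))|}{\varpi(y)},\qquad|g|_k=(1+\varsigma)|g|_X+|Zg|_X .$$
The weight $\varpi$ decreases and $y^{3/4}\varpi$ increases. Hence, for $s>0$,
$$s\int_0^\infty e^{-s|y-y'|}\varpi(y')\,dy'\lesssim\min\{\varpi(y),\varpi(1/s)\},\qquad e^{-sy}\lesssim\frac{\varpi(y)}{\varpi(1/s)}.\tag{3.1}$$

**Lemma 1.** *For $|\arg\sigma|\le3\pi/8$ let $I^+_\sigma g=\int_0^ye^{-\sigma(y-y')}g\,dy'$ and $I^-_\sigma g=\int_y^\infty e^{-\sigma(y'-y)}g\,dy'$. Then*
$$|\sigma||I_\sigma^\pm g|_k+|\partial_yI_\sigma^\pm g|_k\lesssim|g|_k,\qquad|e^{-\sigma y}|_k\lesssim(1+\varsigma)/\varpi(1/|\sigma|).$$

*Proof.* Integrate along the curves $\psi_{ib}(\mathbb R_+)$, whose tangent is $1+O(b_0)$, and use (3.1). For $h=I^\pm_\sigma g$ the $Z$-derivative is controlled by the identity $Zh=I_\sigma^\pm(Zg\pm\zeta'h')$. ∎

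We write $R_\sigma=(I_\sigma^++I_\sigma^-)/(2\sigma)$, which is a right inverse of $\sigma^2-\partial_y^2$.

Let $e_k=e^{\tau t+i\xi\cdot x_h}$ and $\ell=\lambda_0/20$. Define
$$H(k)=\max\{3\ell|\xi|-\operatorname{Re}\tau,\ \operatorname{Re}(e^{\pm i\pi/3}\tau)\}=\ell|\xi|+\max_{a\in\{-1,\,e^{\pm i\pi/3}\}}\operatorname{Re}\big(a(\tau-2\ell|\xi|)\big).$$
The function $H$ is subadditive, and $\max(|\tau|/2,\ell|\xi|)\le H\le|\tau|+3\ell|\xi|$. In particular
$$|e_k|\le e^{H(k)}e^{-c(|\tau|+|\xi|)}\qquad(|t|\le\tfrac14).\tag{3.2}$$
For $j\in\{0,\frac12,1\}$ and a function $g(t,x_h,y)$ on $|t|\le\frac14$, define
$$\|g\|_j=\inf\Big\{\sum_ne^{H(k_n)}\mathfrak m(k_n)^j|g_n|_{k_n}:\ g=\sum_ne_{k_n}g_n\Big\}.$$
The norm $\|g\|_L$ is defined in the same way with the weight $\mathfrak m^{1/2}(|g_n|_{k_n}+|g_n'|_X)$, using only profiles with $g_n(0)=0$. All these spaces are complete.

A superscript $\circ$ means that $\varpi$ is replaced by $1$. Thus $\|\cdot\|^\circ\le2\|\cdot\|$. Multiplying term by term gives
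$$\|fg\|_j\lesssim\|f\|_j^\circ\|g\|_j,\qquad\|(\partial_t,\nabla_h)g\|_0\lesssim\|g\|_1,\qquad\|fg\|_L\lesssim\min\{\|f\|_L^\circ\|g\|_{\frac12},\ \|f\|_L\|g\|^\circ_{\frac12}\}.\tag{3.3}$$
For the last bound, write $(fg)'=f'g+(f/\zeta)Zg$ and note that $|f/\zeta|_X\lesssim|f|_X+|f'|_X$ when $f(0)=0$.

We call $k$ *admissible* in either of two cases:

- $\xi\ne0$ and $\tau$ lies on the tripod $2\ell|\xi|+[0,\infty)\cdot\{1,e^{\pm2\pi i/3}\}$;
- $\xi=0$, $|\tau|\ge\frac12$ and $\arg\tau\in\{0,\pm\frac\pi3,\pm\frac{2\pi}3\}$.

For admissible $k$ and small $\varepsilon$, the number $\sigma^2:=|\xi|^2+\frac35\varepsilon^2\tau^2$ satisfies
$$|\tau|\gtrsim1+|\xi|,\qquad|\arg\tau|\le\tfrac{2\pi}3,\qquad|\arg\sigma^2|\le\tfrac{3\pi}4,\qquad|\sigma|\sim\varsigma.\tag{3.4}$$
The claims on $\sigma$ are clear if $\varepsilon|\tau|\le|\xi|/2$. Otherwise $\arg\tau^2$ is within $O(\varepsilon)$ of $0$ or $\pm2\pi/3$, and they follow again.

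**Lemma 2.** *Let $k_0=(\tau_0,\xi)$ and $\varrho=1+|\tau_0|+|\xi|$. Then $e_{k_0}=\sum c_ne_{k_n}$ for $|t|\le\frac14$, where the $k_n=(\tau_n,\xi)$ are admissible and*
$$\sum|c_n|e^{H(k_n)}(1+|\tau_n|/\varrho)^2\lesssim e^{H(k_0)}.$$
*Hence restricting to admissible frequencies changes the norms $\|\cdot\|_j$ and $\|\cdot\|_L$ by at most a constant factor.*

*Proof.* Let $\mathfrak w(\tau)=e^{H(\tau,\xi)}(1+|\tau|/\varrho)^2$. Let $\mathcal A$ be the Banach space of sums $\sum c_ne^{\tau_nt}$, normed by the infimum of $\sum|c_n|\mathfrak w(\tau_n)$.

Consider $\mathsf E(z)=\cos(2e^{i\pi/3}z)\cos(2e^{-i\pi/3}z)$. Its zeros $z_n$ are simple, $(z_n,0)$ is admissible, and $|\mathsf E'(z_n)|\gtrsim e^{\sqrt3|z_n|}$. On the circles $|z|\in\frac\pi2\mathbb N$ we have $|\mathsf E|\gtrsim e^{\sqrt3|z|}$. The residue theorem gives
$$e^{zt}=\sum_n\frac{\mathsf E(z)}{(z-z_n)\mathsf E'(z_n)}\,e^{z_nt}\qquad(|z|\le\tfrac12).\tag{3.5}$$
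Multiply by $e^{\tau t}$ and use $H(\tau+z_n,\xi)\le H(\tau,\xi)+|z_n|$. This shows that $\tau\mapsto e^{\tau t}$ is continuous into $\mathcal A$.

Now let $\tau$ lie in one of the three sectors cut out by the tripod (for $\xi=0$, the tripod centered at $0$). On that sector $H(z,\xi)=\ell|\xi|+\operatorname{Re}\tilde z$, where $\tilde z=a(z-2\ell|\xi|)$ and $|\arg\tilde z|\le\pi/3$. Set
$$\chi(z)=\Big(\frac{\tilde\tau+\varrho+|\tau|}{\tilde z+\varrho+|\tau|}\Big)^2 .$$
The function $z\mapsto e^{z(t-a)}\chi(z)$ is bounded and holomorphic in the sector. With $m_\tau$ the harmonic measure at $\tau$, Poisson's formula gives
$$e^{\tau t}=\int e^{zt}\,e^{a(\tau-z)}\chi(z)\,dm_\tau(z),\qquad|e^{a(\tau-z)}\chi(z)|\,\mathfrak w(z)\lesssim\mathfrak w(\tau).$$
The integral converges in $\mathcal A$ and can be approximated by finite sums. So every element of the unit ball of $\mathcal A$ is within $\frac12$ of a finite sum over the tripod with bounded total weight. Iterating on the error gives an exact representation. For $\xi=0$, formula (3.5) removes the frequencies with $|\tau|<\frac12$.

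Finally, the weights $\mathfrak m$ and $1+\varsigma$ each grow by at most $C(1+|\tau_n|/\varrho)$ from $k_0$ to $k_n$. This proves the last assertion. ∎

**Lemma 3.** *Suppose $1+\varsigma\lesssim\Lambda$ and $g(0)=0$. There is a profile $g^\flat$ with $g^\flat(0)=0$ such that*
$$|g^\flat|_k\lesssim|g|_k,\qquad|\partial_yg^\flat|_k\lesssim\Lambda|g'|_X,\qquad|\partial_y(g-g^\flat)(y)|\lesssim e^{-c\Lambda}|g'|_X\varpi(y)\quad(y>0).$$

*Proof.* Take a Schwartz function $V$ with $\hat V=1$ on $[-1,1]$, and put
$$g^\flat=\int_{\mathbb R}\Lambda V(\Lambda a)e^{-a^2}\,g\circ\psi_a\,da.$$
We have $\varpi\circ\psi_a\le e^{|a|}\varpi$, $|\psi_a'|\lesssim e^{|a|}$ on $\mathcal P$, and $Z(g\circ\psi_a)=\partial_a(g\circ\psi_a)$. The first two bounds follow, the second after an integration by parts in $a$.

For real $y$, the function $a\mapsto e^{-a^2}\partial_y(g\circ\psi_a)(y)$ is holomorphic for $|\operatorname{Im}a|<b_0$. Its Fourier transform at $m$ is therefore $O(e^{-b_0|m|/2}|g'|_X\varpi(y))$. Only $|m|\ge\Lambda$ contributes to $\partial_y(g-g^\flat)$. ∎

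### 3.2. The moving coordinate and the nonlinear estimate

A *state* is a triple $\mathbf z=(U,q,\mathsf Y)$ with $U=(\varepsilon p,u,\theta)$, $\partial_t\mathsf Y=u_3$ and $\mathsf Y|_{y=0}=0$. It determines the coordinate $x_3=Y:=y+\mathsf Y(t,x_h,y)$ and the quantities
$$J=\partial_yY,\qquad\mathbf u=(u_h,\ u_3+u_h\cdot\nabla_hY),\qquad\rho=\frac{1+\varepsilon^2p}{1+\varepsilon\theta},$$
$$M=M_{\rho,\,\varepsilon\mathbf u,\,1+\varepsilon\theta},\qquad F=M+\varepsilon\delta\sqrt\mu\,q.$$
With $\nabla=(\nabla_h,\partial_y)$, we set
$$\|\mathbf z\|=\|(U,\mathsf Y,\nabla\mathsf Y)\|_1+\|\nabla p\|_0+\sqrt\kappa\,\|(\varepsilon\partial_t,\nabla)(U,\nabla_h\mathsf Y)\|_{\frac12}+\sqrt\kappa\,\|q\|_{\frac12}+\|(\nabla_h\mathsf Y,\varepsilon u_3)\|_L.$$

Let $\mathsf Bq=q(0,v)-(1-\alpha)q(0,v_h,-v_3)$ for $v_3>0$. The *wall condition* is
$$u=0,\qquad\theta=0,\qquad\langle\varphi_3,q\rangle=0\quad\text{at }y=0,\qquad\mathsf Bq\in\mathbb C\varphi_0.\tag{3.6}$$
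It implies (1.2), because then $M=\rho\mu$ on the wall, and the vanishing flux fixes the multiple of $\varphi_0$.

In the new coordinates, $J(\varepsilon\partial_t+v\cdot\nabla_x)$ becomes
$$\mathcal TF=\varepsilon\partial_t(JF)+\nabla_h\cdot(Jv_hF)+\partial_y\big((v_3-v_h\cdot\nabla_hY-\varepsilon u_3)F\big).$$
So (1.1) is the equation $\mathcal F(\mathbf z)=0$, where
$$\mathcal F(\mathbf z)=\frac{\mathcal TM}{\varepsilon\sqrt\mu}+\delta\mathcal Tq+JLq-J\,\Gamma\Big(2\frac{M-\mu}{\sqrt\mu}+\varepsilon\delta q,\ q\Big).$$
We split $\mathcal F=\mathcal L+\mathcal R$, with linear part
$$\mathcal L\mathbf z=(\varepsilon\partial_t+v\cdot\nabla)(\Phi(U)+\delta q)+Lq.$$

A *source* is a function of the form
$$S=S^\perp+(\varepsilon\partial_tG^t+\nabla_h\cdot G^h)\varphi_0^*+\varepsilon\sum_{i=1}^4N_i\varphi_i^*+\delta(\varepsilon\partial_tW^t+\nabla_h\cdot W^h+\partial_yW^3),\qquad\mathbf PS^\perp=0.\tag{3.7}$$
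Its norm $\|S\|_{\mathcal S}$ is the infimum, over such representations, of
$$\sqrt\kappa\,\|\nu^{-1}(S^\perp,W^t,W^h)\|_{\frac12}+\sqrt\kappa\,\|\nu^{-1}W^3\|_L+\|(G^t,G^h)\|_1+\|N\|_0 .$$

**Proposition 6.** *If $\|\mathbf z\|^\circ$ and $\|\tilde{\mathbf z}\|^\circ$ are small, then*
$$\|\mathcal R(\mathbf z)-\mathcal R(\tilde{\mathbf z})\|_{\mathcal S}\lesssim(\|\mathbf z\|^\circ+\|\tilde{\mathbf z}\|^\circ)\,\|\mathbf z-\tilde{\mathbf z}\|.$$

*Proof.* Put $\mathsf e=\rho(\frac52\theta+\frac\varepsilon2|\mathbf u|^2)$. Using $\partial_tJ=\partial_yu_3$, the moments of $\mathcal TM/(\varepsilon\sqrt\mu)$ against $\varphi_0$, $(\varphi_1,\varphi_2,\varphi_3)$ and $\varphi_4$ are
$$\begin{aligned}&\partial_t(\rho J)+\nabla_h\cdot(\rho Ju_h),\\&\varepsilon\big[\partial_t(\rho J\mathbf u)+\nabla_h\cdot(\rho Ju_h\otimes\mathbf u)+(J\nabla_hp-\partial_yp\,\nabla_hY,\ \partial_yp)\big],\\&\varepsilon\big[\partial_t(J\mathsf e)+\nabla_h\cdot(J\mathsf eu_h)-\varepsilon J\partial_tp+\varepsilon u_3\partial_yp\big].\end{aligned}\tag{3.8}$$
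No normal convection term appears. Subtracting the linear parts, we find that $\mathcal R(\mathbf z)$ has the form (3.7) with
$$\begin{aligned}&G^t=\big(\tfrac J{1+\varepsilon\theta}-1\big)(\varepsilon p-\theta),\qquad G^h=(\rho J-1)u_h,\\&(N_1,N_2,N_3)=\partial_t(\rho J\mathbf u-u)+\nabla_h\cdot(\rho Ju_h\otimes\mathbf u)+\big((J-1)\nabla_hp-\partial_yp\,\nabla_hY,\ 0\big),\\&N_4=\partial_t(J\mathsf e-\tfrac52\theta)+\nabla_h\cdot(J\mathsf eu_h)-(J-1)\partial_t(\varepsilon p)+\varepsilon u_3\partial_yp,\\&W^t=(J-1)q,\qquad W^h=(J-1)v_hq,\qquad W^3=-(v_h\cdot\nabla_hY+\varepsilon u_3)q,\\&S^\perp=(\mathbf I-\mathbf P)\Big[\tfrac{\mathcal TM}{\varepsilon\sqrt\mu}-(\varepsilon\partial_t+v\cdot\nabla)\Phi(U)\Big]+(J-1)Lq-J\,\Gamma\Big(2\tfrac{M-\mu}{\sqrt\mu}+\varepsilon\delta q,\ q\Big).\end{aligned}$$

For the bracket in $S^\perp$, use the non-conservative form
$$\mathcal T=J(\varepsilon\partial_t+v_h\cdot\nabla_h)+(v_3-v_h\cdot\nabla_hY-\varepsilon u_3)\partial_y.$$
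The bracket is a finite sum of products of two factors. One is a component of $(\varepsilon\partial_t,\nabla)(U,\nabla_h\mathsf Y)$. The other is a convergent $L^\infty_w$-valued power series in $(U,\nabla\mathsf Y)$ without constant term, uniformly in $\varepsilon$.

Thus every term is at least quadratic in quantities controlled by $\|\mathbf z\|$. The estimate follows from (3.3), (2.1) and $\varepsilon\delta\le\sqrt\kappa$. In each difference, the weight $\varpi$ is placed on the factor $\mathbf z-\tilde{\mathbf z}$. ∎

### 3.3. The Euler state

Let $Y_E$ be the coordinate adapted to the Euler flow, given by Lemma 7. Define $\mathbf z_E$ by $q=0$, $\mathsf Y=Y_E-y$ and
$$U=(\varepsilon p_E,\ u_{E,h},\ \partial_tY_E,\ \theta_E),$$
where the Euler fields are evaluated at $x_3=Y_E$. For this state $\mathbf u=u_E$.

Define $\mathbf z_b$ by $U_j=-U_{E,j}|_{y=0}\,e^{-y/\sqrt\kappa}$ for $j=1,2,4$, where $U_E$ is the first component of $\mathbf z_E$. All other components of $\mathbf z_b$ are zero. Then $\mathbf z_0=\mathbf z_E+\mathbf z_b$ satisfies (3.6).

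**Proposition 7.** $\|\mathbf z_E\|^\circ+\|\mathbf z_b\|+\|\mathcal F(\mathbf z_0)\|_{\mathcal S}\lesssim\gamma$.

*Proof.* Let $g$ be holomorphic and $O(e^{-c\operatorname{Re}y})$ on the domain $\mathcal D$ of Lemma 7. Expand $g$ in a Taylor series in $t$ and a Fourier series in $x_h$. Then write
$$t^n=\frac{n!}{2\pi i}\oint_{|\tau|=n+1}e^{\tau t}\tau^{-n-1}d\tau.$$
The integral converges in the space $\mathcal A$ of Lemma 2. It represents $t^n$ at a cost $e^{n+1}$ times a polynomial in $n$. We have $e<4$, $3\ell<\lambda_0/4$ and $(\varepsilon+\sqrt\kappa)e^{-cy}\lesssim\varpi$. Therefore
$$\|g\|_1^\circ+(\varepsilon+\sqrt\kappa)\|g\|_1\lesssim1,\tag{3.9}$$
and the same holds for every fixed derivative of $g$ in $(t,x_h)$. This bounds $\|\mathbf z_E\|^\circ$. Since $e^{-y/\sqrt\kappa}\lesssim\varpi$, the same expansion gives $\|\mathbf z_b\|+\|\mathcal L\mathbf z_b\|_{\mathcal S}\lesssim\gamma$.

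Next, $\sqrt\kappa\,\|(\mathbf I-\mathbf P)\mathcal F(\mathbf z_E)\|_{1/2}\lesssim\gamma$ by (3.9). By (1.3), the first line of (3.8) equals
$$\varepsilon\partial_t(\varepsilon\rho_0Jp)+\nabla_h\cdot(\varepsilon^2\rho_0Jpu_h),\qquad\rho_0=(1+\varepsilon\theta)^{-1}.$$
Also by (1.3), the two brackets in (3.8) are $O(\varepsilon\gamma e^{-c\operatorname{Re}y})$. So (3.9) gives $\|\mathcal F(\mathbf z_E)\|_{\mathcal S}\lesssim\gamma$. Finally,
$$\mathcal F(\mathbf z_0)=\mathcal F(\mathbf z_E)+\mathcal L\mathbf z_b+\mathcal R(\mathbf z_0)-\mathcal R(\mathbf z_E),$$
and Proposition 6 bounds the last difference. ∎

## 4. Linear estimates and the approximate solution

### 4.1. Knudsen layer

Let $\{f,g\}=\langle v_3f,g\rangle$ and
$$g_0=\varphi_3,\qquad g_1=\hat A_{13}/\eta_0,\qquad g_2=\hat A_{23}/\eta_0,\qquad g_3=\varphi_0,\qquad g_4=\hat B_3/\eta_1.$$
Then $\{\varphi_i,g_j\}=\delta_{ij}$. Let $\mathcal G=\mathcal N+\operatorname{span}(g_1,g_2,g_4)$, so that $L\mathcal G\subset v_3\mathcal G$.

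The part of $\mathcal G$ that is even in $v_3$ is $\mathcal N_0=\operatorname{span}(\varphi_0,\varphi_1,\varphi_2,\varphi_4)$. The form $\{\cdot,\cdot\}$ vanishes on the even part and on the odd part, and it pairs them nondegenerately. So it has signature $(4,4)$ on $\mathcal G$. Let $\mathcal K=\{q:\{q,\mathcal G\}=0\}$.

**Lemma 4.**

*(i) If the profile $h$ is orthogonal to $\mathcal G$ in $L^2_v$, there is a $\mathcal K$-valued profile $q$ with $(\delta v_3\partial_y+L)q=h$ and $|q|_k\lesssim|\nu^{-1}h|_k$.*

*(ii) For $\mathsf b\in L^\infty_w(\{v_3>0\})$ there are $n\in\mathcal N_0$ and a $\mathcal K$-valued profile $q$ with $(\delta v_3\partial_y+L)q=0$ and $\mathsf B(q+n)=\mathsf b$. They satisfy $|n|_w\lesssim|\mathsf b|_w$ and, at the point $\psi_{ib}(y)$,*
$$|q|_w+|Zq|_w\lesssim|\mathsf b|_w(1+y/\delta)^{-2}.$$

*Proof.* **Step 1: penalization.** Choose a real basis $f_1,\dots,f_8$ of $\mathcal G$ with $\{f_i,f_j\}=\epsilon_i\delta_{ij}$ and $\epsilon_i=\pm1$. Set
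$$\Pi q=\sum\epsilon_i\{q,f_i\}f_i,\qquad L'q=L(q-\Pi q)+\sum\{q,f_i\}v_3f_i.$$
We have $L\mathcal K\perp\mathcal G$, and $\mathbf Pq=-\Pi(\mathbf I-\mathbf P)q$ on $\mathcal K$. Hence (2.1) gives $\langle L'q,q\rangle\gtrsim\|\nu^{1/2}q\|^2_{L^2_v}$. Moreover $K'=\nu-L'$ satisfies (2.2).

We claim that
$$(\delta v_3\partial_y+L')q=h,\qquad\mathsf Bq=\mathsf b\tag{4.1}$$
has a unique bounded solution on $\mathbb R_+$, and that
$$\|q\|_\infty+\|\nu^{-1}\delta v_3\partial_yq\|_\infty\lesssim d:=\|\nu^{-1}h\|_\infty+|\mathsf b|_w.$$
By scaling take $\delta=1$. Replace $L'$ by $\nu-sK'$ with $0\le s\le1$; this operator is still coercive. Test the equation with $e^{-2c|y-y_0|}q$. Since $\alpha>0$, the boundary term is at least $-C|\mathsf b|_w^2$. Therefore
$$\sup_{y_0}\|q\|_{L^2((y_0,y_0+1)\times\mathbb R^3)}\lesssim d.$$

Let $\mathsf T$ be the explicit inverse of $v_3\partial_y+\nu$ with $\mathsf Bq=0$. Iterating the integral equation once gives $\|q\|_\infty\lesssim d+\|K'\mathsf TK'q\|_\infty$. Denote by $v,v',v''$ the three velocities in the last term. By (2.2), we may discard the following regions at a cost $o(1)\|q\|_\infty$ as $n\to\infty$: a velocity exceeds $n$; two consecutive velocities are within $1/n$; or $|v_3'|<1/n$.

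In the remaining region all kernels are bounded and decay exponentially in $|y-y'|$. Its contribution is at most $C_nd$ by the local $L^2$ bound. This proves the a priori estimate. The method of continuity in $s$ gives existence.

**Step 2: weights and analyticity.** Conjugating (4.1) by $\varpi$, or by $(1+cy/\delta)^{-2}$ with $c$ small, adds a small multiple of $v_3q$. So the estimate persists with either weight.

For real $a$, the function $q_a=q\circ\psi_a$ solves
$$\big((1+(e^{-a}-1)e^{-y})\,\delta v_3\partial_y+L'\big)q_a=h\circ\psi_a,\qquad\mathsf Bq_a=\mathsf b.$$
For $|\operatorname{Re}a|,|\operatorname{Im}a|<b_0$ this is a small holomorphic perturbation of (4.1). Hence $q$ extends to a profile with the same weighted bound. Differentiating in $a$ bounds $Zq$.

**Step 3: removing the penalization.** If $h\perp\mathcal G$, then $c_i=\{q,f_i\}$ solves $\delta c_i'+\epsilon_ic_i=0$. Thus $(\delta v_3\partial_y+L')\Pi q=0$, and $q-\Pi q$ proves (i).

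For (ii), let $q[\mathsf b]$ solve (4.1) with $h=0$. Boundedness forces $c_i=0$ when $\epsilon_i=-1$. Let $c(\mathsf b)\in\mathbb C^4$ be the values at $y=0$ of the other four. It suffices to find $n\in\mathcal N_0$ with $c(\mathsf b-\mathsf Bn)=0$. By dimension, it is enough to show that $n\mapsto c(\mathsf Bn)$ is injective.

Suppose $c(\mathsf Bn)=0$ with $n$ real. Then $q=q[\mathsf Bn]$ is $\mathcal K$-valued, decays, and solves the unpenalized equation. Since $\mathsf B(q-n)=0$, at $y=0$ we have
$$0\ge\{q-n,q-n\}=\{q,q\}=\frac2\delta\int_0^\infty\langle Lq,q\rangle\,dy.$$
So $q\in\mathcal N\cap\mathcal K=\{0\}$. Then $\alpha n=\mathsf Bn=0$ for $v_3>0$, and $n=0$. ∎

### 4.2. Resolvent estimate

Fix an admissible $k$ with $|\tau|\le\Lambda$. In this subsection the norm $|\cdot|$ of a profile is $|\cdot|_k$. Boundary values and coefficients of exponentials are measured by $(1+\varsigma)$ times their modulus.

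Let $D=(i\xi,\partial_y)$ and $\omega=(|\tau|/\kappa)^{1/2}+|\xi|$. By (3.4) and the choice of $\Lambda$,
$$\mathfrak m\sim\kappa\omega^2,\quad\omega\gtrsim\kappa^{-1/2},\quad\varsigma\lesssim\min(\omega,|\tau|),\quad\varepsilon\mathfrak m\sim\delta\omega^2\lesssim\varsigma,\quad\delta\omega\lesssim\min(\sqrt\varepsilon,\sqrt\kappa\,\varsigma).\tag{4.2}$$
In particular $\varpi(1/\omega)\sim1$. Since $\varpi(1/\varsigma)\gtrsim\min(1,\sqrt\kappa\,\varsigma)^{3/4}$, we also have
$$\varsigma\lesssim\omega\,\varpi(1/\varsigma),\qquad\delta\omega\lesssim\varepsilon^{1/8}\varpi(1/\varsigma).\tag{4.3}$$

Define $\mathcal L_k(U,q)=(\varepsilon\tau+v\cdot D)(\Phi(U)+\delta q)+Lq$, and the norms
$$[U,q]=|U|+\omega^{-1}(|U'|+|q|)+\varsigma^{-1}|u_3'|+\mathfrak m^{-1}(|p'|+\varsigma|p|),$$
$$[S]=\omega^{-1}|\nu^{-1}S|+\inf\big\{\varsigma^{-1}|G|+\mathfrak m^{-1}|N|+\omega^{-1}|\Sigma|\big\}.$$
The infimum runs over all decompositions
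$$\langle\varphi_0,S\rangle=G+\delta\Sigma_0',\qquad\Sigma_0(0)=0,\qquad\langle\varphi_i,S\rangle=\varepsilon N_i+\delta\Sigma_i'\quad(1\le i\le4).$$

**Proposition 8.** *For small $\varepsilon$, the equation $\mathcal L_k(U,q)=S$ has a solution satisfying (3.6) with $[U,q]\lesssim[S]$.*

*Proof.* Let $[S]\le1$. Call a term *negligible* if its norm $[\cdot]$ is $O(\varepsilon^{1/8})$. By iteration, it suffices to solve the equation up to a negligible term, with (3.6) and $[U,q]\lesssim1$.

Call $\varepsilon\sum N_i\varphi_i^*$ a *force* if $|N|\lesssim\mathfrak m$. Two facts follow directly from (4.2).

- **(a)** If $|q|\lesssim\omega$, then $\delta(\varepsilon\tau+iv_h\cdot\xi)q$ is a force plus a negligible term.
- **(b)** If $\mathbf Pq=0$ and $|q|+\omega^{-1}|q'|\lesssim\omega$, the same is true of $\delta(\varepsilon\tau+v\cdot D)q$.

Every $q$ constructed below has $\nu^{-1}v_3\partial_yq$ bounded, so it has a trace at $y=0$.

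**Step 1: the kinetic part of the source.** Take $G,N,\Sigma$ nearly attaining the infimum. Then also $\delta|\Sigma'|\lesssim\omega$. Put $q_1=\sum_{i=0}^4\Sigma_ig_i$ and
$$S_1=S-(\delta v_3\partial_y+L)q_1-Gv_3\varphi_3-\varepsilon\sum N_i\varphi_i^*.$$
Then $\mathbf PS_1=0$ and $|\nu^{-1}S_1|\lesssim\omega$.

Let $s_j=\langle g_j,S_1\rangle$ for $j=1,2,4$, and let $s_3=G$. The function $S_1-v_3\sum_{j=1,2,4}s_j\varphi_j$ is orthogonal to $\mathcal G$. Let $q_2$ be the corresponding solution from Lemma 4(i). By (a),
$$S=\mathcal L_k(0,q_1+q_2)+v_3\sum_{j=1}^4s_j\varphi_j+\text{force}+\text{negligible}.$$

**Step 2: smoothing.** Define $\tilde U_0=0$, $\tilde U_3=I_\varsigma^+s_3$, and $\tilde U_j=I_\omega^+s_j$ for $j=1,2,4$. Then $[\tilde U,0]\lesssim1$, $\tilde U(0)=0$, and
$$R:=\mathcal L_k(\tilde U,0)-v_3\sum_{j=1}^4s_j\varphi_j=(\varepsilon\tau+iv_h\cdot\xi)\Phi(\tilde U)-v_3\Big(\omega\sum_{j=1,2,4}\tilde U_j\varphi_j+\varsigma\tilde U_3\varphi_3\Big).$$
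So $|R|+\omega^{-1}|R'|\lesssim\omega$. Put $q_3=-L^{-1}(\mathbf I-\mathbf P)R$, a combination of components of $\hat A$ and $\hat B$, and apply (b).

The moments of $R$ against $\varphi_1,\dots,\varphi_4$ are $\varepsilon\tau(\tilde u,\frac52\tilde\theta)$, so they form a force. Its moment against $\varphi_0$ is $-\varepsilon\tau\tilde\theta+i\xi\cdot\tilde u_h-\varsigma\tilde u_3$. It therefore remains to treat a source
$$G\varphi_0^*+\varepsilon\sum N_i\varphi_i^*,\qquad|G|+\omega^{-1}|G'|\lesssim\varsigma,\qquad|N|\lesssim\mathfrak m.$$

**Step 3: the Navier–Stokes part.** Call a profile $g$ *regular* if $|g|+\omega^{-1}|g'|+\omega^{-2}|g''|\lesssim1$. For $U=(\varepsilon p,u,\theta)$ put
$$\vartheta=\theta-\tfrac25\varepsilon p,\qquad q_4=-\hat A:Du-\hat B\cdot D\vartheta.$$
If $u$ and $\vartheta$ are regular and $|Dp|\lesssim\mathfrak m$, then
$$(\mathbf I-\mathbf P)\mathcal L_k(U,q_4)=\tfrac25\varepsilon B\cdot Dp+\delta(\mathbf I-\mathbf P)(\varepsilon\tau+v\cdot D)q_4$$
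is negligible. Let $\Delta=D\cdot D$ and $\beta=\frac35\varepsilon^2\tau$. The five moment equations are
$$\begin{aligned}&\tfrac52\tau\vartheta-\kappa\eta_1\Delta\vartheta=N_4,\qquad D\cdot u=G+\varepsilon\tau\vartheta-\beta p,\\&\tau u-\kappa\eta_0(\Delta u+\tfrac13DD\cdot u)+Dp=(N_1,N_2,N_3).\end{aligned}\tag{4.4}$$

Let $\omega_0^2=|\xi|^2+\tau/(\kappa\eta_0)$ and $\omega_1^2=|\xi|^2+5\tau/(2\kappa\eta_1)$. We take principal roots for $\omega_0$, $\omega_1$ and $\sigma$. By (3.4), Lemma 1 applies to all three, with $|\omega_i|\sim\omega$ and $|\sigma|\sim\varsigma$. In particular, the problem $\kappa(\omega_i^2-\partial_y^2)g=h$, $g(0)=0$, has a regular solution when $|h|\lesssim\mathfrak m$. We solve the first equation of (4.4) in this way.

Put $G_1=G+\varepsilon\tau\vartheta$ and $\tilde N=(N_1,N_2,N_3)+\frac43\kappa\eta_0DG_1$, so that $|\tilde N|\lesssim\mathfrak m$. For a constant $a$ to be chosen, set
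$$p_0=R_\sigma(\tau G_1-i\xi\cdot\tilde N_h)-\partial_yR_\sigma\tilde N_3,\qquad p=p_0+ae^{-\sigma y},\qquad d=G_1-\beta p.$$
Define $u$ by
$$\kappa\eta_0(\omega_0^2-\partial_y^2)u=\tilde N-Dp-\kappa\eta_0Dd,\qquad u(0)=0.$$
By construction $D\cdot\tilde N-\Delta p=\tau d$. Hence $\Xi=D\cdot u-d$ is a bounded solution of $(\omega_0^2-\partial_y^2)\Xi=0$, and it vanishes identically if $\Xi(0)=0$.

With $d_0=G_1-\beta p_0$, we compute
$$\Xi(0)=\Xi_0+a\,\frac{\sigma+\kappa\eta_0\beta\omega_0}{\kappa\eta_0(\sigma+\omega_0)},\qquad\Xi_0=\int_0^\infty e^{-\omega_0y}\Big(\frac{\tilde N_3-p_0'}{\kappa\eta_0}-d_0'\Big)dy-d_0(0).$$
Since $|\kappa\beta\omega_0|\lesssim\delta\omega\,\varsigma\ll\varsigma$, the coefficient of $a$ has modulus comparable to $\varsigma/(\kappa\omega)$.

Lemma 1 and (4.2) give $|p_0'|+\varsigma|p_0|\lesssim\mathfrak m$ and $|d_0|+\omega^{-1}|d_0'|\lesssim\varsigma$. Moreover
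$$\tilde N_3-p_0'=\sigma^2R_\sigma\tilde N_3-\partial_yR_\sigma(\tau G_1-i\xi\cdot\tilde N_h).$$
By (3.1), $(1+\varsigma)$ times this function is $O(\mathfrak m\,\varpi(1/\varsigma))$, uniformly in $y$. With (4.3) we obtain $|\Xi_0|\lesssim\omega\,\varpi(1/\varsigma)$.

So $\Xi(0)=0$ for some $a$ with $|a|\lesssim\mathfrak m\varsigma^{-1}\varpi(1/\varsigma)$. Lemma 1 now gives $|p'|+\varsigma|p|\lesssim\mathfrak m$. It follows that $u$ is regular and $|u_3'|=|d-i\xi\cdot u_h|\lesssim\varsigma$. The last equation of (4.4) holds with the error $\frac43\kappa\eta_0\beta Dp=O(\varepsilon^{3/2}\mathfrak m)$, which is negligible.

To obtain $\theta(0)=0$, we add the thermal mode
$$\vartheta^{th}=-\tfrac25\varepsilon p(0)e^{-\omega_1y},\qquad u^{th}=\tfrac25\delta\eta_1D\vartheta^{th},\qquad p^{th}=0,$$
together with its $q_4$. It solves the first two homogeneous equations of (4.4) exactly, and the third with the negligible error $O(\delta\omega\,\mathfrak m)$. It has $|\partial_yu_3^{th}|\lesssim\delta\omega^2\lesssim\varsigma$, and it leaves a trace $|u(0)|\lesssim\delta\omega$.

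**Step 4: the wall.** Let $U$ be the sum of the fields from Steps 2 and 3, and let $q=q_1+\dots+q_4$. The mass flux of $q$ at $y=0$ is $\Sigma_0(0)=0$. Apply Lemma 4(ii) with $\mathsf b=-\mathsf Bq$. This gives $q_5$ and $n=\sum_{j\ne3}n_j\varphi_j$, both of size $O(\omega)$.

Add $q_5+e^{-y/\delta}\sum_{j=1,2,4}n_j\varphi_j$ to $q$, and subtract $\delta n_je^{-y/\delta}$ from $U_j$ for $j=1,2,4$. Now $q$ satisfies (3.6). The terms containing $n_j$ cancel in $\mathcal L_k$, so the only new error is $\delta(\varepsilon\tau+iv_h\cdot\xi)q_5$. By (a), this is negligible apart from its force. That force has moments $\delta\Sigma_i'$ with
$$\Sigma_i=-\int_y^\infty\langle\varphi_i,(\varepsilon\tau+iv_h\cdot\xi)q_5\rangle\,dy'\qquad(1\le i\le4).$$
The decay of $q_5$ gives $|\Sigma|\lesssim\delta\varsigma\omega$, so the force is negligible too.

The remaining traces of $u$ and $\theta$ are $O(\delta\omega)$. Subtract $U_j(0)e^{-\omega y}$ for $j=1,2,4$, and subtract $u_3(0)e^{-\varsigma y}$ from $u_3$. By Lemma 1 and (4.3), these corrections have norm $O(\varepsilon^{1/8})$. Since $[\mathcal L_k(U,0)]\lesssim[U,0]$ for fields with $p=0$, they produce a negligible error. ∎

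### 4.3. Proof of Theorem 2

**Proposition 9.** *For each real source $S$ there is a real state $\mathbf z$ satisfying (3.6) such that $\|\mathbf z\|\lesssim\|S\|_{\mathcal S}$ and, for real $y$,*
$$|\nu^{-1}(\mathcal L\mathbf z-S)|_w\lesssim e^{-c\Lambda}\varpi(y)\|S\|_{\mathcal S}.$$

*Proof.* By Lemma 2, expand each component in (3.7) over admissible frequencies. Discard the terms with $|\tau|>\Lambda$. In the remaining terms of $W^3$, replace each profile $g$ by $g^\flat$. By (3.2) and Lemma 3, the total change obeys the stated exponential bound.

What is left has the form $\sum e_{k_n}S_n$, and
$$\sum e^{H(k_n)}\mathfrak m(k_n)[S_n]\lesssim\|S\|_{\mathcal S}.$$
This follows from (4.2) and $\mathfrak m/\omega\sim\sqrt\kappa\,\mathfrak m^{1/2}$. For $W^3$ we take $\Sigma_i=\langle\varphi_i,g^\flat\rangle$ and use $\delta\Lambda\le1$.

Solve each term by Proposition 8, and put $\mathsf Y=u_3/\tau$. By (4.2), the state $e_k(U,q,\mathsf Y)$ has norm $\lesssim e^{H(k)}\mathfrak m\,[U,q]$. Indeed, $\nabla\mathsf Y$ is controlled because $\varsigma\lesssim|\tau|$. The derivative term in the last norm of $\|\mathbf z\|$ is controlled by
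$$|\partial_y(i\xi\mathsf Y,\varepsilon u_3)|_X\lesssim\frac{\varsigma}{|\tau|}\,\frac{|u_3'|_k}{1+\varsigma}\lesssim[U,q].$$
Sum over $n$. Finally average $\mathbf z$ with $\overline{\mathbf z(t,x_h,\bar y)}$, which has the same norm, to make it real. ∎

Start from $\mathbf z_0$ and $S_0=\mathcal F(\mathbf z_0)$. Given $\mathbf z_n$ and $S_n$, let $\mathbf z_{n+1}-\mathbf z_n$ be the state given by Proposition 9 for $-S_n$, and put
$$S_{n+1}=\mathcal R(\mathbf z_{n+1})-\mathcal R(\mathbf z_n).$$
For small $\gamma$, Propositions 6 and 7 give $\|S_n\|_{\mathcal S}\lesssim2^{-n}\gamma$ by induction. Also, $\mathcal F(\mathbf z_n)-S_n$ is the sum of the first $n$ errors from Proposition 9. Hence $\mathbf z_n$ converges to a real state $\mathbf z$ satisfying (3.6), with
$$\|\mathbf z-\mathbf z_E\|\lesssim\gamma,\qquad|\nu^{-1}\mathcal F(\mathbf z)|_w\lesssim e^{-c\Lambda}\varpi(y).$$

Since $J=1+O(\gamma)$, the map $y\mapsto Y$ is a bi-Lipschitz bijection of $\mathbb R_+$, and $\varpi(Y)\sim\varpi(y)$. In the variable $x_3=Y$, define $F^a=M+\varepsilon\delta\sqrt\mu\,q$. It satisfies (1.2), and its residual is $E=\mathcal F(\mathbf z)/J$. Furthermore
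$$f^a=\Phi(\varepsilon p,\mathbf u,\theta)+O\big(\varepsilon\varpi+\varepsilon e^{-cy}\big)\quad\text{in }L^\infty_w .$$
The quantities $(\varepsilon p,\mathbf u,\theta,Y)$ differ from those of $\mathbf z_E$ by $O(\varpi)$. The Euler fields are Lipschitz, and $\varepsilon|p_E|\lesssim\varpi$. Therefore $|f^a-f_E|_w\lesssim\varpi$.

The last assertion of Theorem 2 holds because $(u_h,\theta)$ vanishes at $y=0$ and has $y$-derivative $O(\kappa^{-1/2})$. ∎

## 5. A priori estimates for the remainder

We return to the original time scale and prove Theorem 3. Constants may now depend on the Euler data.

### 5.1. Positivity

**Lemma 5.** *Let $F=\mu+\sqrt\mu\,g$ satisfy (1.2), and (1.1) with an added source $\sqrt\mu\,\tilde E$, for $t\ge t_0$. If $\sup_t\|g\|_\infty$ is small, then $h=F_-/\sqrt\mu$ obeys*
$$\|h(t)\|_\infty\lesssim e^{-c(t-t_0)/(\varepsilon\delta)}\|h(t_0)\|_\infty+\delta\sup\|\nu^{-1}\tilde E\|_\infty.$$

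*Proof.* The function $h$ vanishes for $|v|\le R$, where $R\to\infty$ as $\|g\|_\infty\to0$. The collision frequency of $F$ is at least $\nu/2$. The gain term satisfies
$$Q_+(F,F)\ge-2Q_+(\mu+\sqrt\mu|g|,\ \sqrt\mu\,h)\ge-C\sqrt\mu\,w^{-1}(1+\nu\|g\|_\infty)\|h\|_\infty.$$
For $|v|\ge R$ the factor $1+\nu\|g\|_\infty$ is $o(1)\nu$. The outgoing flux in (1.2) is positive, so $h(v)\le h(v_h,-v_3)$ on the incoming boundary.

Integrate along specularly reflected trajectories, in the time $s=(t-t_0)/(\varepsilon\delta)$. This gives
$$wh(s)\le e^{-\nu s/2}\|h(0)\|_\infty+\int_0^s\nu e^{-\nu(s-s')/2}\big(o(1)\|h(s')\|_\infty+\delta\|\nu^{-1}\tilde E\|_\infty\big)ds'.$$
The claim follows by absorbing the $o(1)$ term. ∎

Apply the lemma to $F^a$ on $[-T,0]$. Since $1/(\varepsilon\delta)\ge\Lambda$, we get $\|h(0)\|_\infty\lesssim e^{-c\Lambda}$. We also have $|h|_w\le\varepsilon|f^a|_w\lesssim(1+x_3)^{-3/4}$. Therefore
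$$\|h(0)\|_2^2\lesssim\|h(0)\|_\infty^{1/2}\int_0^\infty(1+x_3)^{-9/8}dx_3.$$
This proves the first assertion of Theorem 3.

### 5.2. $L^2$-energy estimate

The function $\sqrt\mu\,r$ satisfies (1.2), and
$$\partial_tr+\varepsilon^{-1}v\cdot\nabla_xr+(\varepsilon\delta)^{-1}Lr=\delta^{-1}\Gamma(2f^a+r,\,r)-\varepsilon^{-1}E.\tag{5.1}$$
Suppose $\|r\|_\infty$ stays below a fixed constant. The boundary term in the energy identity is nonnegative, by the Cauchy–Schwarz inequality. By (2.1),
$$\delta^{-1}\Big|\int_\Omega\langle\Gamma(2f^a+r,r),r\rangle\,dx\Big|\le\frac c{\varepsilon\delta}\|\nu^{\frac12}(\mathbf I-\mathbf P)r\|_2^2+\frac C\kappa\|\nu^{\frac12}r\|_2^2$$
with $c$ small. Since $\kappa^{-1}\ll(\varepsilon\delta)^{-1}$, the dissipation absorbs the $(\mathbf I-\mathbf P)$ part of the last term. Gronwall's inequality gives
$$\|r(t)\|_2\lesssim e^{CT/\kappa}\big(\|r_{in}\|_2+\varepsilon^{-1}e^{-c\Lambda}\big).\tag{5.2}$$

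### 5.3. $L^\infty$-estimate

**Lemma 6.** *If the right side of (5.1) is replaced by $g$, then*
$$\sup_t\|r\|_\infty\lesssim\|r_{in}\|_\infty+\varepsilon\delta\sup_t\|\nu^{-1}g\|_\infty+\delta^{-3/2}\sup_t\|r\|_2.$$

*Proof.* This is the argument of [10], in the half-space form used in [11]. In the variables $(t/(\varepsilon\delta),x/\delta)$ the parameters disappear. Let $\mathsf U$ be the solution operator of $\partial_t+v\cdot\nabla_x+\nu$ with the boundary condition. A backward trajectory meets the wall at most once. So $\mathsf U$ is explicit, and it is bounded in terms of $\|r_{in}\|_\infty+\|\nu^{-1}g\|_\infty$.

After iterating Duhamel's formula once, it remains to estimate $K\mathsf UKr$. By (2.2), at a cost $o(1)\|r\|_\infty$ we may discard velocities larger than $n$, pairs of velocities within $1/n$, and final flights of duration outside $[1/n,n]$.

In what remains, the point at which $r$ is evaluated depends on the velocity of the final flight. This dependence is at most two-to-one and has Jacobian at least $n^{-3}$. The Cauchy–Schwarz inequality bounds the term by $C_n$ times the $L^2$ norm of $r$ on a ball of radius $C_n$. In the original variables this is at most $C_n\delta^{-3/2}\|r\|_2$. ∎

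### 5.4. Proof of Theorem 3

For (5.1) we have
$$\varepsilon\delta\|\nu^{-1}g\|_\infty\lesssim\varepsilon\|r\|_\infty+\delta e^{-c\Lambda},$$
and the first term can be absorbed. Take $C_0=CT+1$, with $C$ from (5.2). Then (5.2) and Lemma 6 give
$$\|r\|_2+\|r\|_\infty\lesssim(\kappa\varepsilon)^{-3/2}\varepsilon^3e^{-1/\kappa}\lesssim\varepsilon^{3/2}.$$

Local existence and uniqueness on time intervals of length $c\varepsilon\delta$ follow by contraction with $\mathsf U$ and (2.1), in the space $L^\infty_t(L^\infty_w\cap L^2)\cap L^2_tL^2(\nu\,dx\,dv)$. The bound above lets us continue the solution up to time $T$. Lemma 5 with $\tilde E=0$ and $h(0)=0$ gives $F\ge0$. ∎

## Appendix A. Analytic Euler flows

**Lemma 7.** *Suppose the norm in (2.3) is at most $\gamma$, with $\gamma$ small. Then (1.3) has an analytic solution, and there is a function $Y_E(t,x_h,y)$ with*
$$\partial_tY_E+u_{E,h}\cdot\nabla_hY_E=u_{E,3}\ \text{ at }x_3=Y_E,\qquad Y_E|_{t=0}=y,\qquad Y_E|_{y=0}=0.$$
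*The functions $Y_E-y$ and $(u_E,\theta_E,p_E)(t,x_h,Y_E)$, and their $y$-derivatives, are holomorphic and $O(\gamma e^{-c\operatorname{Re}y})$ on*
$$\mathcal D=\{|t|<4,\ |\operatorname{Im}x_h|<\lambda_0/4,\ y\in\mathcal H_{\lambda_0/4}\}.$$

*Proof.* We first recover $u$ from $\mathsf w=\operatorname{curl}u$. For $\xi\ne0$, solve
$$(|\xi|^2-\partial_3^2)u_3=i\xi_1\mathsf w_2-i\xi_2\mathsf w_1,\qquad u_3(0)=0.$$
Then determine $u_h$ from $i\xi\cdot u_h=-\partial_3u_3$ and $i\xi_1u_2-i\xi_2u_1=\mathsf w_3$. For $\xi=0$, take $u_3=0$ and integrate $\partial_3u_h=(\mathsf w_2,-\mathsf w_1)$ from infinity. The explicit kernels give
$$\|(u,\nabla u)\|_{(\lambda)}\lesssim\|\mathsf w\|_{(\lambda)}\qquad(\lambda_0/2\le\lambda\le\lambda_0).$$
Since $u_3$ vanishes at the wall, Cauchy's estimate yields
$$\|u\cdot\nabla g\|_{(\lambda')}\lesssim(\lambda-\lambda')^{-1}\|\mathsf w\|_{(\lambda)}\|g\|_{(\lambda)}.$$

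Apply the abstract Cauchy–Kovalevskaya theorem [16], with complex time, to the equations for $(\mathsf w,\theta,\nabla\theta)$. That theorem solves $\dot g=\mathcal V(g)$ for $|t|<c(\lambda_0-\lambda)/C_*$ in a Banach scale, provided $\mathcal V$ maps a ball at level $\lambda$ into level $\lambda'$ with Lipschitz constant $C_*/(\lambda-\lambda')$ and $\mathcal V(0)=0$. Here $C_*\lesssim\gamma$. We obtain a holomorphic solution for $|t|<c/\gamma$, with $\|\cdot\|_{(\lambda_0/2)}$-norm $O(\gamma)$. The field $\partial_tu+u\cdot\nabla u$ is curl free and decays exponentially. Its integral from $x_3=\infty$ defines $p_E$.

Let $X(t,a,y)$ be the flow of $u_E$ starting from $(a,y)$. For $|t|<4$, on a slightly smaller complex domain, $X-\mathrm{id}$ and its first derivatives are $O(\gamma e^{-c\operatorname{Re}y})$. Also $X_3-y=O(\gamma\min(|y|,1))$, so $X_3$ stays in $\mathcal H_{\lambda_0/2}$. Invert $a\mapsto X_h(t,a,y)$ and define $Y_E(t,X_h,y)=X_3$. This function has the stated properties. ∎
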